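\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{mainthm}{Main Theorem}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}

\newcommand{\ca}[1]{\mathcal{#1}}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\Mbar}{\overline{\ca M}}
\newcommand{\DR}{\mathsf{DR}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\DRL}{DRL}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Corr}{Corr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\codim}{codim}
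\DeclareMathOperator{\spe}{sp}

\title[The Deninger--Murre decomposition]{Double ramification cycles and the
Deninger--Murre decomposition of compactified Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a compactified Jacobian, multiplication by $N$ is only a rational map. We
prove that the closure of its graph is the pushforward of a double ramification
cycle, and that these closures compose as if the maps were morphisms. It follows
that the class of the closure is a polynomial in $N$ whose coefficients are
orthogonal projectors. This extends the decomposition of Beauville and
Deninger--Murre to fine compactified Jacobians over the moduli space of stable
marked curves, to versal families of reduced planar curves, and to moduli spaces
of one-dimensional sheaves on the plane, non-reduced supports included. In these
cases we deduce the motivic decomposition conjecture of Corti and Hanamura. We
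also construct a bigraded Pontryagin product on the Chow groups, and show that
neither this ring nor the relative motive depends on the stability condition or,
for the plane, on the Euler characteristic.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Much of what is known about algebraic cycles on Jacobians comes from raising line
bundles to powers. We first recall how this works for a family $C\to B$ of smooth
curves of genus $g$ over a smooth base. Let $J\to B$ be the Jacobian, and let
$\Gamma_N\subset J\times_BJ$ be the graph of $L\mapsto L^{\otimes N}$. In the ring
of relative correspondences with rational coefficients we have
\begin{equation}\label{eq:two}
[\Gamma_N]=\sum_{k=0}^{2g}N^kp_k
\qquad\text{and}\qquad
[\Gamma_{N'}]\circ[\Gamma_N]=[\Gamma_{N'N}],
\end{equation}
with classes $p_k$ independent of $N$. The second identity is obvious. The first is
a theorem of Deninger and Murre \cite{DM}, which builds on work of Beauville
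\cite{Beauville}. Comparing coefficients shows that the $p_k$ are orthogonal
projectors. They decompose the relative motive of $J$, and they give the Chow
groups of $J$ a second grading, by weight.

The graph $\Gamma_N$ is the locus of pairs $(L_1,L_0)$ for which
$L_1^{\otimes N}\otimes L_0^{-1}$ is trivial. It is therefore a \emph{double
ramification} (DR) locus. We use this point of view to prove \eqref{eq:two} for
singular curves.

\subsection{Multiplication on compactified Jacobians}

When $C\to B$ has singular fibres, $J$ is replaced by a proper moduli space
$f\colon M\to B$ of stable sheaves. We have two classes of examples in mind.
\begin{enumerate}
\item[(I)] The fibres of $C\to B$ are reduced with planar singularities, the family
deforms these singularities versally, and $M$ is a fine compactified Jacobian with a
universal sheaf. This covers the spaces of \cite{KP} over $B=\Mbar_{g,n}$, for
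$n\ge1$ and any nondegenerate stability condition.
\item[(II)] The base $B$ is the space of \emph{all} plane curves of degree $m\ge3$,
and $M=M_{m,\chi}$ is Le Potier's moduli space of stable one-dimensional sheaves of
degree $m$ and Euler characteristic $\chi$, with $\gcd(m,\chi)=1$.
\end{enumerate}

Tensor powers of stable sheaves need not be stable, or even vary in a flat family.
So multiplication by $N$ is only a rational map from $M$ to itself, and we now write
$\Gamma_N$ for the closure of its graph. If the sheaves have degree $d\neq0$, we fix
a line bundle $H$ on $C$ of relative degree $\ell>0$ and use the map
\[
L\mapsto L^{\otimes N}\otimes H^{\otimes(1-N)d/\ell},
\]
for those $N$ which make the last exponent an integer.

\begin{mainthm}\label{main:DM}
In cases \textup{(I)} and \textup{(II)}, both identities \eqref{eq:two} hold in the
Chow group of $M\times_BM$. The classes $p_0,\dots,p_{2g}$ are orthogonal
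projectors whose sum is the diagonal, and
\[
\CH_*(M)=\bigoplus_{k=0}^{2g}\CH_*^{(k)}(M),
\]
where $\Gamma_N$ acts on $\CH_*^{(k)}(M)$ as multiplication by $N^k$.
\end{mainthm}

No boundary corrections appear in either identity, although closures of graphs of
rational maps do not usually compose.

\subsection{Graph closures as DR cycles}

For a line bundle $L$ of total degree $0$ on a family of nodal curves, the cycle
$\DR(L)$ is the pullback of the closure of the zero section in the universal Picard
stack. It is computed by Pixton's formula \cite{JPPZ,BHPSS}, or equivalently by
Chern classes of $r$th roots of $L$ \cite{CH}. This theory does not apply directly on
$M\times_BM$, where the curves need not be nodal and the sheaves need not be
invertible. However, stable reduction gives an alteration
$\rho\colon Y\to M\times_BM$, a nodal curve over $Y$, and line bundles $L_1,L_0$ on
it which agree generically with the two universal sheaves.

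\begin{mainthm}\label{main:DR}
In cases \textup{(I)} and \textup{(II)} we have
\[
[\Gamma_N]=\frac1{\deg\rho}\,\rho_*\DR\bigl(L_1^{\otimes N}\otimes
H^{\otimes(1-N)d/\ell}\otimes L_0^{-1}\bigr).
\]
\end{mainthm}

The projector $p_k$ is thus obtained by taking the coefficient of $N^k$ in Pixton's
formula and pushing it forward.

Both theorems rest on one observation. A sheaf $F$ on a fibre $C_t$ has a class
$z(F)$ in the Chow group of zero-cycles of $C_t$, and this class commutes with
specialisation. The equation $z(F_0)=Nz(F_1)+\text{constant}$ therefore holds on the
graph closure, on the image of the DR locus, and on the support of a composite of
graph closures. We show that it forces any component which is large enough to affect
our identities to meet the locus of line bundles on integral nodal curves. On that
locus multiplication is a morphism, and the identities are clear.

\subsection{Applications}

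\subsubsection{The motivic decomposition conjecture}
Corti and Hanamura \cite{CoHa} conjectured that the decomposition theorem for a
proper map is induced by relative projectors in Chow groups. In cases (I) and (II)
the transposes of the $p_k$ are such projectors. In particular they split the
perverse filtration on $H^*(M,\bb Q)$.

\subsubsection{Independence of the stability condition and of \texorpdfstring{$\chi$}{chi}}
Two compactified Jacobians of the same degree are birational. We show that the
closure of the graph of the birational map is an isomorphism of relative motives
which respects the weights. In case (II) we use the rational maps
$M_{m,\chi}\dashrightarrow M_{m,\chi'}$ given by $N$th powers. They exist only for
$N$ in an arithmetic progression, but the classes of their graph closures are
polynomial in $N$, and the value of this polynomial at $N=1$ is an isomorphism. For
$\chi$ coprime to $m$, this lifts the $\chi$-independence theorem of Maulik and Shen
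\cite{MS} to relative Chow motives.

\subsubsection{A Pontryagin product}
The closure of the graph of the tensor product defines an associative and
commutative product on $\CH_*(M)$, under which weights add. The isomorphisms above
preserve it. The cup product behaves differently: it depends on the stability
condition \cite{BMSY2} and on $\chi$ \cite{LMP}.

\subsection{Earlier work}

The closest result is due to Bae, Feusi, Iribar L\'opez and Molcho
\cite[Theorem 2]{BFIM}. They prove \eqref{eq:two} for principally polarised
degenerations of torus rank at most one, using logarithmic resolutions of the
multiplication map and the Fourier transform. The plan of producing projectors from
graph closures is theirs. Their Conjecture 3 asks for a weight filtration in higher
torus rank, and they announce further work on it for stable curves. Main
Theorem~\ref{main:DM} provides such a filtration, with a splitting, for compactified
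Jacobians of every torus rank. It also applies to degenerations which are not
toroidal.

Maulik, Shen and Yin constructed motivic decompositions for integral planar curves
\cite{MSY1} and for $\mathrm{GL}_n$ Hitchin systems \cite{MSY2}, starting from Fourier
transforms. Their work also makes use of convolution. For stable curves, the Fourier
transform is related to DR cycles in \cite{BMP}, and it is used in \cite{BMSY2} to
show that the graded ring of the perverse filtration is independent of stability. Our
dimension count is modelled on those of Ng\^o \cite{Ngo} and Arinkin \cite{Arinkin}.
The gain in that count for non-integral curves is the one exploited in the support
theorems of \cite{MSV,MS}. The polynomiality of Pixton's formula is due to Pixton and
Zagier \cite{Pixton}, with another proof by Spelier \cite{Spelier}.

We treat only Jacobians, so we do not settle the conjecture of \cite{BFIM} for general
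abelian varieties. We also make no claim about cup products, for which a
multiplicative splitting need not exist \cite{BMSY1}.

\section{Definitions and precise statements}

We isolate the properties of (I) and (II) that we need, and then state
Theorems~\ref{thm:A}, \ref{thm:B} and~\ref{thm:C}.

\subsection{Conventions}

The ground field is $\bb C$, and points are $\bb C$-points. Chow groups have
coefficients in $\bb Q$; we use the intersection theory of \cite{Fulton,Vistoli}. The
base $B$ is a smooth connected separated Deligne--Mumford stack of finite type and of
dimension $b$.

We fix a flat projective morphism $C\to B$ whose fibres are connected curves of
arithmetic genus $g\ge1$. Each fibre is assumed to be locally a divisor on a smooth
surface. It may be reducible or non-reduced. We assume that the open set $B^\sm$ over
which the fibres are smooth is non-empty. Smooth curves count as nodal.

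\subsection{Families and their compactified Jacobians}

For $t\in B$, let $g^\nu(t)$ be the sum of the geometric genera of the irreducible
components of $(C_t)_{\mathrm{red}}$.

\begin{definition}\label{def:regular}
The family $C\to B$ is \emph{strictly $\delta$-regular} if, for every integral closed
substack $Z\subseteq B$ and general $t\in Z$, we have
\[
\codim_BZ\ge g-g^\nu(t),
\]
with strict inequality unless $C_t$ is integral and nodal.
\end{definition}

\begin{definition}\label{def:jac}
A \emph{compactified Jacobian of degree $d$} is a proper representable morphism
$f\colon M\to B$, together with an $M$-flat coherent sheaf $\ca F$ on $C\times_BM$,
such that:
\begin{enumerate}
\item $M$ is smooth and connected, and every fibre of $f$ has dimension $g$;
\item over the locus of integral curves, $(M,\ca F)$ is the moduli space of
torsion-free sheaves of rank $1$ and degree $d$, with a universal sheaf;
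\item for each $t\in B$, the identity component $\Pic^0(C_t)$ of the Picard group acts
on $M_t$, and $\ca F_{P\cdot x}\cong P\otimes\ca F_x$.
\end{enumerate}
\end{definition}

Condition (1) implies that $f$ is flat. We call $x\in M$ \emph{invertible} if $\ca F_x$
is a line bundle. If $C_t$ is integral and nodal then $M_t$ is irreducible, so its
non-invertible points form a closed subset of dimension at most $g-1$.

\begin{proposition}\label{prop:examples}
In cases \textup{(I)} and \textup{(II)}, the family is strictly $\delta$-regular and
$M$ is a compactified Jacobian. Moreover $f$ has full support: every simple summand
in the decomposition of $Rf_*\bb Q$ has support $B$.
\end{proposition}

\begin{proof}
Let $Z$ and $t$ be as in Definition~\ref{def:regular}, and let $c$ be the number of
irreducible components of $C_t$.

In case (I), let $\delta$ be the sum of the $\delta$-invariants of the singularities of
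$C_t$. Then $g-g^\nu(t)=\delta-(c-1)$. Near $t$, the substack $Z$ lies in the
$\delta$-constant locus. By versality this locus has codimension $\delta$, and nodal
curves are dense in it \cite{DH}. This gives the required inequalities.
Definition~\ref{def:jac} holds by \cite{Esteves} and \cite[Theorems A and C]{MRV}, and
full support is proved in \cite{MSV}.

In case (II) we have $b=3m+g-1$. A family of integral plane curves of degree $m'$ and
geometric genus $g'$ has dimension at most $3m'+g'-1$, and if equality holds then its
general member is nodal \cite{Zariski}. We apply this to the reduced components of
$C_t$, of degrees $m_1,\dots,m_c$, and find
\[
\codim_BZ\ge g-g^\nu(t)+3\Bigl(m-\sum_jm_j\Bigr)+(c-1).
\]
The last two terms vanish together only if $C_t$ is integral, and in that case
equality forces $C_t$ to be nodal. The space $M_{m,\chi}$ is a smooth connected
projective fine moduli space \cite{LePotier}, and the fibres of the Fitting support map
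have dimension $g$ \cite{MS,Yuan}. Tensoring by $\Pic^0(C_t)$ preserves the Fitting
support and the Hilbert polynomials of all subsheaves, so it preserves stability. Full
support is proved in \cite{MS}.
\end{proof}

From now on $C\to B$ is strictly $\delta$-regular.

\subsection{Correspondences and graph closures}

Let $s\ge0$, and let $M_0,\dots,M_s$ be compactified Jacobians of degrees
$d_0,\dots,d_s$. We put
\[
X=M_1\times_B\dots\times_BM_s\times_BM_0,\qquad
\Corr(M_1,\dots,M_s;M_0)=\CH_{b+sg}(X).
\]
The stack $X$ is integral, since it is flat over $B$ with integral generic fibre. Let
$U\subseteq X$ be the dense open set where $C_t$ is integral and nodal and all of
$x_0,\dots,x_s$ are invertible.

Given $\alpha\in\Corr(M_1,\dots,M_s;M_0)$ and
$\alpha'\in\Corr(M'_1,\dots,M'_{s'};M_i)$ with $i\ge1$, we define
\[
\alpha\circ_i\alpha'=p_*\Delta_{M_i}^!(\alpha\times\alpha').
\]
Here $\Delta^!_{M_i}$ is the refined Gysin map of the diagonal of the smooth stack $M_i$,
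and $p$ is the proper projection which forgets $M_i$. The result is a correspondence in
which $M'_1,\dots,M'_{s'}$ replace $M_i$. For $s=s'=1$ this is the composition of
\cite{CoHa}.

The same formula lets $\alpha$ act as a multilinear map on Chow groups. If $s=1$, it also
gives maps $\CH_*(M_1\times_BS)\to\CH_*(M_0\times_BS)$ for each $B$-scheme $S$ of finite
type. These operations are associative, because refined Gysin maps commute with each
other and with proper pushforward.

Let $a=(a_1,\dots,a_s)\in\bb Z^s$, and let $A$ be a line bundle on $C$ whose relative
degree satisfies
\begin{equation}\label{eq:degree}
a_1d_1+\dots+a_sd_s+\deg A=d_0.
\end{equation}
Over $B^\sm$ we then have the morphism
\begin{equation}\label{eq:map}
(F_1,\dots,F_s)\longmapsto F_1^{\otimes a_1}\otimes\dots\otimes F_s^{\otimes a_s}\otimes A
\end{equation}
to $M_0$. We write $\Gamma(a;A)\subseteq X$ for the closure of its graph. It has dimension
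$b+sg$.

\subsection{The DR cycle}\label{sec:DR}

Let $\mathfrak{Pic}$ be the stack of prestable curves of genus $g$ with a line bundle of
total degree $0$, and let $\bar e$ be the closure of the locus of trivial bundles. Take a
prestable curve over a smooth variety $Y$ with such a line bundle $L$, classified by
$\sigma_L\colon Y\to\mathfrak{Pic}$. As in \cite{BHPSS,CH}, we set
\[
\DRL(L)=\sigma_L^{-1}(\bar e),\qquad
\DR(L)=\sigma_L^![\bar e]\in\CH_{\dim Y-g}(\DRL(L)).
\]
We use the same symbol for the image of this class in $\CH_*(Y)$. Over the locus of
irreducible curves, $\DR(L)$ is the refined pullback of the zero section of the
semiabelian Jacobian.

\subsection{Nodal models}

\begin{definition}
A \emph{nodal model} of $X$ consists of a proper surjective generically finite morphism
$\rho\colon Y\to X$ from a smooth variety, a prestable curve $\widetilde C\to Y$, a
$Y$-morphism $\phi\colon\widetilde C\to C\times_BY$, and line bundles $L_0,\dots,L_s$ on
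$\widetilde C$. We require that, over $\rho^{-1}(U)$, the map $\phi$ is an isomorphism which
identifies each $L_i$ with the pullback of the sheaf $\ca F_i$ of $M_i$.
\end{definition}

\begin{lemma}
Nodal models exist.
\end{lemma}

\begin{proof}
Let $\bb P$ be the fibre product over $C\times_BX$ of the spaces
$\operatorname{Proj}\operatorname{Sym}\ca F_i$. It is projective over $X$, and over $U$ it
equals $C\times_BU$. The identity map of this curve is a section over $U$ of the stack of
stable maps to the fibres of $\bb P\to X$. In a fixed genus and degree that stack is
proper over $X$ \cite{AV}. So the closure of the section is proper over $X$, and it maps
isomorphically onto $X$ over $U$. Choose a proper generically finite surjection from a
smooth variety $Y$ onto this closure. Let $\widetilde C$ be the source of the resulting
stable map, and let $L_i$ be the pullback of $\ca O(1)$ from the $i$th factor of $\bb P$.
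\end{proof}

\subsection{Statements}

The first theorem contains Main Theorem~\ref{main:DR}.

\begin{letterthm}\label{thm:A}
For every nodal model of $X$ and every $(a,A)$ satisfying \eqref{eq:degree}, we have
\begin{equation}\label{eq:A}
[\Gamma(a;A)]=\frac1{\deg\rho}\,\rho_*\DR\bigl(L_1^{\otimes a_1}\otimes\dots\otimes
L_s^{\otimes a_s}\otimes\phi^*A\otimes L_0^{-1}\bigr).
\end{equation}
For fixed line bundles $A_1,\dots,A_q$ on $C$, the class
$[\Gamma(a;\bigotimes_jA_j^{\otimes c_j})]$ is given by a polynomial of degree at most $2g$
in $(a,c)$, on the set of integer vectors for which it is defined.
\end{letterthm}

\begin{letterthm}\label{thm:B}
Whenever the left side is defined, we have
\[
[\Gamma(a;A)]\circ_i[\Gamma(a';A')]=[\Gamma(a\circ_ia';\,A\otimes A'^{\otimes a_i})],
\]
where $a\circ_ia'=(a_1,\dots,a_{i-1},\,a_ia'_1,\dots,a_ia'_{s'},\,a_{i+1},\dots,a_s)$.
\end{letterthm}

Fix a line bundle $H$ on $C$ of relative degree $\ell>0$. For a compactified Jacobian $M$ of
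degree $d$ and an integer $N$ with $\ell\mid(1-N)d$, we put
\[
\Gamma_N=\Gamma\bigl(N;H^{\otimes(1-N)d/\ell}\bigr)\subseteq M\times_BM.
\]
Together with Proposition~\ref{prop:examples}, the next theorem gives Main
Theorem~\ref{main:DM} and the three applications.

\begin{letterthm}\label{thm:C}
Let $f\colon M\to B$ be a compactified Jacobian of degree $d$.
\begin{enumerate}
\item There are unique $p_0,\dots,p_{2g}\in\Corr(M;M)$ such that
$[\Gamma_N]=\sum_kN^kp_k$ for all $N$ as above. They are orthogonal idempotents whose sum is
the diagonal. Hence $\CH_*(M)$ is the direct sum of the groups
$\CH_*^{(k)}(M)=p_k\CH_*(M)$. The Chow groups of every base change of $M$, and in particular
of every fibre, decompose in the same way.
\item Let $M'$ be a compactified Jacobian of degree $d'$ with
$\gcd(d',\ell)=\gcd(d,\ell)$, and let $p'_k$ be its projectors. There is an invertible
$\Phi\in\Corr(M;M')$ with $\Phi\circ p_k=p'_k\circ\Phi$ for all $k$. These isomorphisms are
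compatible with composition, and $\Phi=[\Gamma(1;\ca O_C)]$ if $d=d'$.
\item There is a commutative and associative product
\[
*\colon\CH_i^{(k)}(M)\otimes\CH_j^{(k')}(M)\to\CH_{i+j-b}^{(k+k')}(M)
\]
which is preserved by the isomorphisms $\Phi$. If $d=0$, it is induced by
$\Gamma(1,1;\ca O_C)$, and the closure of the zero section is its unit.
\item If $f$ has full support, then the transpose of $p_k$ acts on $Rf_*\bb Q$ as a projector
with image $\IC(R^kf_*\bb Q|_{B^\sm})[-k]$.
\end{enumerate}
\end{letterthm}

In (4), the complex $\IC(V)$ is normalised to restrict to $V$ on $B^\sm$.

\begin{remark}
The strictness in Definition~\ref{def:regular} cannot be dropped. Take an elliptic surface
with a fibre of type $I_2$, and a section $\sigma$ through the non-identity component $E$ of
that fibre. Then $\Gamma_N$ sends $[\sigma]$ to $[N\sigma]$. The intersection number of this
class with $E$ is $1$ for odd $N$ and $0$ for even $N$, so $[\Gamma_N]$ is not polynomial in $N$.
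\end{remark}

\section{Zero-cycles and a dimension bound}

\subsection{The zero-cycle of a sheaf}

Let $\tau=\sum_i\tau_i$ be the Riemann--Roch map from coherent sheaves to Chow groups, where
$\tau_i$ is the part of dimension $i$. We use three of its properties
\cite[Theorem 18.3]{Fulton}.
\begin{itemize}
\item The top term of $\tau(F)$ is the cycle of $F$.
\item For a line bundle $P$ we have $\tau(P\otimes F)=\operatorname{ch}(P)\cap\tau(F)$.
\item The map $\tau$ commutes with Gysin restriction to a Cartier divisor with trivial normal
bundle.
\end{itemize}
For a coherent sheaf $F$ on $C_t$ we define
\[
z(F)=\tau_0(F)-\tau_0(\ca O_{C_t})\in\CH_0(C_t).
\]
For a line bundle this gives $z(P)=c_1(P)\cap[C_t]$. If $x$ is a point of a compactified
Jacobian, we write $z(x)=z(\ca F_x)$.

By an \emph{arc} we mean a smooth connected affine curve $T$ with a point $0$, and we write
$\eta$ for its generic point. A flat projective family of curves $D\to T$ has a
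specialisation homomorphism $\spe\colon\CH_0(D_\eta)\to\CH_0(D_0)$, obtained by taking
closures and intersecting with $D_0$ \cite[\S20.3]{Fulton}. It commutes with proper
pushforward. For a line bundle $L$ on $D$ it satisfies
\begin{equation}\label{eq:sp}
\spe(c_1(L|_{D_\eta}))=c_1(L|_{D_0})\cap[D_0].
\end{equation}

\begin{lemma}\label{lem:z}
Let $M$ be a compactified Jacobian, and let $x\in M_t$.
\begin{enumerate}
\item If $T\to M$ is an arc which sends $0$ to $x$ and whose generic point lies over $B^\sm$,
then $z(x)=\spe(c_1(\ca F_\eta))$.
\item For $P\in\Pic^0(C_t)$ we have $z(P\cdot x)=z(x)+z(P)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The surface $C_T$ is integral, and $\ca F_T$ is a line bundle on its generic fibre. So
$\tau(\ca F_T)-\tau(\ca O_{C_T})$ has no part of dimension $2$, and its part of dimension $1$
restricts to $c_1(\ca F_\eta)$ on the generic fibre. Both sheaves are flat over $T$. Restricting
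to the fibre over $0$ therefore gives $\tau_1(\ca F_x)=[C_t]$ and statement (1).

An arc as in (1) exists for every $x$, since $M$ is irreducible. Hence
\[
\tau_0(P\otimes\ca F_x)=\tau_0(\ca F_x)+c_1(P)\cap\tau_1(\ca F_x)=\tau_0(\ca F_x)+z(P),
\]
which is (2).
\end{proof}

\subsection{Level sets}

\begin{lemma}\label{lem:level}
Let $K\subseteq M_t$ be a closed subset which is invariant under $\Pic^0(C_t)$, and let
$W\subseteq K$ be a subvariety on which $z$ is constant. Then $\dim W\le\dim K-g^\nu(t)$.
\end{lemma}

\begin{proof}
Write $[C_t]=\sum_jn_j[C_j]$, and let $\nu\colon\bigsqcup_jC_j^\nu\to C_t$ be the normalisation
of the reduced curve. Pullback is a surjection from $\Pic^0(C_t)$ to the abelian variety
$J^\nu=\prod_j\Pic^0(C_j^\nu)$, which has dimension $g^\nu(t)$. The homomorphism
$P\mapsto z(P)$ factors through
\begin{equation}\label{eq:ab}
J^\nu\to\CH_0(C_t),\qquad(P_j)_j\mapsto\sum_jn_j\,\nu_*c_1(P_j).
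\end{equation}
The kernel of $\nu_*$ on zero-cycles is spanned by differences of points lying over the same
singular point of $(C_t)_{\mathrm{red}}$ \cite[Example 1.8.1]{Fulton}, so it is countable. The
torsion of $J^\nu$ is also countable. Thus \eqref{eq:ab} has countable kernel.

Choose a locally closed subvariety $V\subseteq\Pic^0(C_t)$ of dimension $g^\nu(t)$ which is
quasi-finite over $J^\nu$, and consider the action map $V\times W\to K$. If $P\cdot w=x$, then
$z(P)=z(x)-z(w)$ by Lemma~\ref{lem:z}, and the right side depends only on $x$. This leaves
countably many choices of $P\in V$, and $P$ determines $w$. The fibres of $V\times W\to K$ are
therefore countable. As we work over $\bb C$, they are finite, and so
$g^\nu(t)+\dim W\le\dim K$.
\end{proof}

\subsection{The dimension bound}

Fix $(a,A)$ satisfying \eqref{eq:degree}. For a point $(x_1,\dots,x_s,x_0)$ of $X$ over $t$,
consider the equation
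\begin{equation}\label{eq:star}
z(x_0)=a_1z(x_1)+\dots+a_sz(x_s)+z(A|_{C_t})\quad\text{in }\CH_0(C_t).
\end{equation}

\begin{proposition}\label{prop:bound}
Let $S\subseteq X$ be a closed subset all of whose points satisfy \eqref{eq:star}. Then
$\dim(S\setminus U)<b+sg$. Consequently the restriction map
$\CH_{b+sg}(S)\to\CH_{b+sg}(S\cap U)$ is injective.
\end{proposition}

\begin{proof}
Let $S'$ be an irreducible component of $S\setminus U$, let $Z$ be its image in $B$, and let
$t\in Z$ be general. Consider the projection from $S'_t$ to $\prod_{i\ge1}(M_i)_t$, a space of
dimension $sg$. By \eqref{eq:star}, the class $z(x_0)$ is constant on each fibre. By
Lemma~\ref{lem:level}, the fibres have dimension at most $g-g^\nu(t)$. Together with
Definition~\ref{def:regular}, this gives
\begin{equation}\label{eq:ineq}
\dim S'_t\le sg+g-g^\nu(t)\qquad\text{and}\qquad\dim Z\le b-g+g^\nu(t).
\end{equation}
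It suffices to show that one of these inequalities is strict.

If $C_t$ is not an integral nodal curve, then the second is strict by
Definition~\ref{def:regular}. Otherwise, every point of $S'_t$ has a non-invertible coordinate
$x_i$. If $i\ge1$, the image of this part of $S'_t$ under the projection has dimension at most
$sg-1$. If $i=0$, we apply Lemma~\ref{lem:level} with $K$ the set of non-invertible points, and
find that the fibres of this part have dimension at most $g-1-g^\nu(t)$. So the first inequality
is strict.

The last assertion follows from the excision sequence.
\end{proof}

\begin{lemma}\label{lem:graph}
Every point of $\Gamma(a;A)$ satisfies \eqref{eq:star}. Over the open set where $C_t$ is integral
and nodal and $x_1,\dots,x_s$ are invertible, \eqref{eq:map} is a morphism and $\Gamma(a;A)$ is its
graph. In particular $x_0$ is invertible there.
\end{lemma}

\begin{proof}
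Given a point of $\Gamma(a;A)$, choose an arc in $\Gamma(a;A)$ through it whose generic point lies
over $B^\sm$. On the generic fibre we have
\[
c_1(\ca F_{0,\eta})=\sum_{i\ge1}a_ic_1(\ca F_{i,\eta})+c_1(A_\eta).
\]
Applying $\spe$ gives \eqref{eq:star}, by Lemma~\ref{lem:z} and \eqref{eq:sp}.

On the stated open set, \eqref{eq:map} defines a morphism to $M_0$ by
Definition~\ref{def:jac}(2). Its graph is irreducible, and it is closed because $M_0\to B$ is
separated. So it is the closure of its part over $B^\sm$.
\end{proof}

\section{Proof of Theorem~\ref{thm:A}}

\subsection{The formula}

Let $L$ be the line bundle on $\widetilde C$ which appears in \eqref{eq:A}.

\begin{lemma}\label{lem:DRL}
Every point of $\rho(\DRL(L))$ satisfies \eqref{eq:star}.
\end{lemma}

\begin{proof}
Let $y\in Y$ lie over $(x_1,\dots,x_s,x_0)\in X_t$. Choose an arc in $Y$ through $y$ whose generic
point lies over $B^\sm$. On the generic fibre, $\phi$ is an isomorphism which identifies $L_i$ with
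$\ca F_i$. Specialisation commutes with $\phi_*$, so Lemma~\ref{lem:z} and \eqref{eq:sp} give
\[
\phi_*\bigl(c_1(L_i)\cap[\widetilde C_y]\bigr)=z(x_i),\qquad
\phi_*\bigl(c_1(\phi^*A)\cap[\widetilde C_y]\bigr)=z(A|_{C_t}).
\]
It therefore suffices to show that $c_1(L)\cap[\widetilde C_y]=0$ when $y\in\DRL(L)$.

For such $y$, the pair $(\widetilde C_y,L|_{\widetilde C_y})$ is a point of $\bar e$. Trivial
bundles on smooth curves are dense in $\bar e$. So this pair is the special fibre of a family over
another arc, in which the line bundle is trivial on the generic fibre. The vanishing follows from
\eqref{eq:sp}.
\end{proof}

Put $S=\Gamma(a;A)\cup\rho(\DRL(L))$. Both sides of \eqref{eq:A} are defined in $\CH_{b+sg}(S)$. By
Lemmas~\ref{lem:graph} and~\ref{lem:DRL} and Proposition~\ref{prop:bound}, it is enough to compare
them on $S\cap U$.

Let $J$ be the semiabelian Jacobian over the locus of integral nodal curves in $B$, with zero
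section $e$. The line bundle
$\bigotimes_{i\ge1}\ca F_i^{\otimes a_i}\otimes A\otimes\ca F_0^{-1}$ defines a morphism $U\to J$.
It is smooth, because $\ca F_0$ occurs with exponent $-1$. The preimage of $e$ is
$\Gamma(a;A)\cap U$, so $e^![U]=[\Gamma(a;A)\cap U]$. By Section~\ref{sec:DR}, the restriction of
$\DR(L)$ to $\rho^{-1}(U)$ is $e^![\rho^{-1}(U)]$. Refined pullback commutes with proper
pushforward, so
\[
\rho_*e^![\rho^{-1}(U)]=\deg\rho\cdot e^![U]=\deg\rho\cdot[\Gamma(a;A)\cap U].
\]
This proves \eqref{eq:A}.

\subsection{Polynomiality}

The results of this subsection are known \cite{Pixton,Spelier}. We include a proof by finite
differences, in the spirit of \cite{Spelier}, to have them in the form that we need.

Let $G$ be a connected graph with vertex set $V$ and oriented edge set $E$, and let
$\partial\colon\bb Z^E\to\bb Z^V$ be the boundary map. For $\delta\in\bb Z^V$ of sum zero, put
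\[
W_r(G,\delta)=\bigl\{w\in\{0,\dots,r-1\}^E:\partial w\equiv\delta\bmod r\bigr\}.
\]
For every polynomial $Q\in\bb Q[w_\eps:\eps\in E]$, the expression
\begin{equation}\label{eq:sum}
r^{-h^1(G)}\sum_{w\in W_r(G,\delta)}Q(w)
\end{equation}
is a polynomial in $r$ for large $r$ \cite[Proposition $3''$]{JPPZ}. We write
$\mathsf T_G(Q,\delta)$ for its constant term. If $Q$ also depends polynomially on $r$, it follows
that we may set $r=0$ in $Q$ without changing the constant term.

\begin{lemma}\label{lem:poly}
The function $\delta\mapsto\mathsf T_G(Q,\delta)$ is a polynomial of degree at most $\deg Q$.
\end{lemma}

\begin{proof}
We use induction on $\deg Q$, for all graphs at once. If $Q$ is constant then \eqref{eq:sum} equals
$Q$. In general, fix an edge $\eps$ with basis vector $1_\eps$, and put
$\delta'=\delta+\partial1_\eps$. The shift $w\mapsto w+1_\eps$ identifies $W_r(G,\delta)$ with
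$W_r(G,\delta')$, except that the value $w_\eps=0$ is replaced by $w_\eps=r$. Hence
\[
\sum_{W_r(G,\delta)}Q(w+1_\eps)-\sum_{W_r(G,\delta')}Q(w)
=\sum_{\substack{w\in W_r(G,\delta')\\w_\eps=0}}\bigl(Q(w+r1_\eps)-Q(w)\bigr).
\]
We multiply by $r^{-h^1(G)}$ and take constant terms.

If $\eps$ is a bridge, then for large $r$ the index set on the right is either empty or all of
$W_r(G,\delta')$. The summand is divisible by $r$, so the right side contributes $0$. If $\eps$ is not
a bridge, then the index set is $W_r(G\setminus\eps,\delta')$ and $h^1(G\setminus\eps)=h^1(G)-1$. The
right side then contributes $\mathsf T_{G\setminus\eps}(Q',\delta')$, where $Q'$ is the restriction
of $\partial Q/\partial w_\eps$ to $w_\eps=0$. Thus
\[
\mathsf T_G(Q,\delta')-\mathsf T_G(Q,\delta)
=\mathsf T_G\bigl(Q(w+1_\eps)-Q(w),\delta\bigr)-\mathsf T_{G\setminus\eps}(Q',\delta'),
\]
where the last term is omitted for a bridge. By induction, the right side is a polynomial in $\delta$
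of degree less than $\deg Q$. The vectors $\partial1_\eps$, for $\eps$ in a spanning tree, form a basis
of the lattice of vectors of sum zero. The lemma follows.
\end{proof}

\begin{proposition}\label{prop:poly}
Let $\pi\colon D\to Y$ be a prestable curve of genus $g$ over a smooth variety, with line bundles
$P_1,\dots,P_n$. On the lattice of $u\in\bb Z^n$ for which $P(u)=\bigotimes_iP_i^{\otimes u_i}$ has
total degree $0$, the class $\DR(P(u))\in\CH^g(Y)$ is a polynomial in $u$ of degree at most $2g$.
\end{proposition}

\begin{proof}
By the main theorem of \cite{BHPSS} (see also \cite{CH}), $\DR(P)$ is the constant term in $r$ of the
codimension $g$ part of
\begin{multline*}
\exp\Bigl(-\frac12\pi_*c_1(P)^2\Bigr)
\sum_{G}\sum_{\delta}\frac{r^{-h^1(G)}}{|\Aut G|}\\
\cdot\sum_{w\in W_r(G,\delta)}(j_{G,\delta})_*\prod_{\eps\in E}
\frac{1-\exp\bigl(-\frac12w_\eps(r-w_\eps)(\psi_\eps+\psi'_\eps)\bigr)}{\psi_\eps+\psi'_\eps}.
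\end{multline*}
Here $G$ runs over the prestable graphs of genus $g$, the map $j_{G,\delta}$ is the gluing map of the
stratum with graph $G$ and multidegree $\delta$, and $\psi_\eps,\psi'_\eps$ are the cotangent classes at
the two branches of a node.

Only the finitely many graphs with at most $g$ edges contribute. The pullback to $Y$ of the gluing map
of $G$ has finitely many connected components. On each of them the multidegree of $P(u)$ is a linear
function $\delta(u)$. The term $\prod_\eps(\psi_\eps+\psi'_\eps)^{k_\eps-1}$ on this component contributes
in codimension $\sum k_\eps$, and its coefficient is a constant multiple of
$\mathsf T_G(\prod w_\eps^{2k_\eps},\delta(u))$. By Lemma~\ref{lem:poly}, this coefficient is a polynomial
in $u$ of degree at most $2\sum k_\eps$. Finally, $\pi_*c_1(P(u))^2$ has codimension $1$ and is quadratic
in $u$.
\end{proof}

The nodal model does not depend on $(a,A)$. Applying Proposition~\ref{prop:poly} to the line bundles
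$L_0,\dots,L_s,\phi^*A_1,\dots,\phi^*A_q$ and using \eqref{eq:A} completes the proof of
Theorem~\ref{thm:A}.\qed

\section{Proof of Theorem~\ref{thm:B}}

Write $\Gamma=\Gamma(a;A)$ and $\Gamma'=\Gamma(a';A')$, and let $\Gamma''\subseteq X''$ be the graph
closure on the right side of the theorem. Let $U''\subseteq X''$ be the open set where the curve is
integral and nodal and all coordinates are invertible. The class $[\Gamma]\circ_i[\Gamma']$ is defined on
the closed set
\[
S=p(\Gamma\times_{M_i}\Gamma')\subseteq X'',
\]
which contains $\Gamma''$.

By Lemma~\ref{lem:graph}, a point of $\Gamma\times_{M_i}\Gamma'$ satisfies
\[
z(x_0)=\sum_{j=1}^sa_jz(x_j)+z(A|_{C_t}),\qquad
z(x_i)=\sum_{k=1}^{s'}a'_kz(x'_k)+z(A'|_{C_t}).
\]
Substituting the second equation into the first shows that every point of $S$ satisfies the equation
\eqref{eq:star} which belongs to $\Gamma''$. By Proposition~\ref{prop:bound}, it suffices to prove the
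theorem on $S\cap U''$.

Consider a point of $\Gamma\times_{M_i}\Gamma'$ over $U''$. All the $x'_k$ are invertible. By
Lemma~\ref{lem:graph}, $\Gamma'$ is the graph of a morphism near this point, and $x_i$ is invertible. Now
all of $x_1,\dots,x_s$ are invertible, so $\Gamma$ is also the graph of a morphism near this point. Its
projection to $M_i$ is smooth there, since the invertible locus of each $M_j$ is smooth over $B$. So the
fibre product is transverse over $U''$, and $p$ maps it isomorphically onto the graph of the composite
morphism. That graph is $\Gamma''\cap U''$.\qed

\section{Proof of Theorem~\ref{thm:C}}

\subsection{Rational exponents}

Consider compactified Jacobians $M_0,\dots,M_s$, with $s\ge1$, whose degrees all have the same greatest
common divisor with $\ell$. The vectors $a\in\bb Z^s$ for which
\[
c=\frac1\ell\Bigl(d_0-\sum_{i\ge1}a_id_i\Bigr)
\]
is an integer form a non-empty union of cosets of $\ell\bb Z^s$. They are therefore Zariski dense in
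$\bb Q^s$. By Theorem~\ref{thm:A}, there is a unique polynomial map
\[
\gamma_{M_1,\dots,M_s;M_0}\colon\bb Q^s\to\Corr(M_1,\dots,M_s;M_0)
\]
whose value at each such $a$ is $[\Gamma(a;H^{\otimes c})]$. It has degree at most $2g$. By
Theorem~\ref{thm:B},
\begin{equation}\label{eq:operad}
\gamma(a)\circ_i\gamma(a')=\gamma(a\circ_ia')
\end{equation}
on a Zariski dense set of pairs $(a,a')$. Both sides are polynomial, so \eqref{eq:operad} holds for all
rational $a$ and $a'$.

\subsection{The projectors}

Write $\gamma_{M;M}(N)=\sum_{k=0}^{2g}N^kp_k$. Then \eqref{eq:operad} reads
\[
\sum_{j,k}N'^jN^k\,p_j\circ p_k=\sum_kN'^kN^k\,p_k.
\]
So $p_k\circ p_k=p_k$, and $p_j\circ p_k=0$ for $j\ne k$. The sum of the $p_k$ is $[\Gamma_1]$, the class of
the diagonal. This proves (1).

\subsection{Change of compactified Jacobian}

Put $\Phi=\gamma_{M;M'}(1)$. By \eqref{eq:operad}, these correspondences are compatible with composition,
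and $\gamma_{M';M}(1)$ is an inverse of $\Phi$. We also have
\[
\Phi\circ\gamma_{M;M}(N)=\gamma_{M;M'}(N)=\gamma_{M';M'}(N)\circ\Phi.
\]
Taking the coefficient of $N^k$ proves (2).

Let us check when the hypothesis of (2) holds in our examples. Over $\Mbar_{g,n}$ we can take $H$ to be the
line bundle of a marking. Then $\ell=1$, and all degrees are allowed. In case (II) we take $H=\ca O(1)$, so
that $\ell=m$ and $d=\chi+m(m-3)/2$. Given $\chi$ and $\chi'$ coprime to $m$, choose an odd integer $u$
coprime to $m$ with $u\chi\equiv\chi'\bmod m$. Then $ud\equiv d'\bmod m$, so $\gcd(d,m)=\gcd(d',m)$.

\subsection{The Pontryagin product}

Let $*$ be the product induced by $\mu=\gamma_{M,M;M}(1,1)$. It is commutative, because exchanging the two
inputs turns $\gamma(a_1,a_2)$ into $\gamma(a_2,a_1)$. It is associative, because
$\mu\circ_1\mu=\gamma(1,1,1)=\mu\circ_2\mu$. The definition of the action on Chow groups shows that it sends
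cycles of dimensions $i$ and $j$ to a cycle of dimension $i+j-b$.

If $\mu'$ denotes the product of $M'$, then \eqref{eq:operad} gives
\[
\gamma_{M;M'}(N)\circ\mu=\gamma_{M,M;M'}(N,N)
=\bigl(\mu'\circ_1\gamma_{M;M'}(N)\bigr)\circ_2\gamma_{M;M'}(N).
\]
So every $\gamma_{M;M'}(N)$ is a ring homomorphism. Taking $M'=M$ shows that weights add, and taking $N=1$
shows that $\Phi$ preserves the product.

If $d=0$, the closure of the zero section is the graph closure with $s=0$ and $A=\ca O_C$. By
Theorem~\ref{thm:B}, composing $\mu$ with it gives the diagonal. This proves (3).

\subsection{The decomposition theorem}

Relative correspondences act on $Rf_*\bb Q$ compatibly with composition \cite{CoHa}. The transposes
$p_k^t$ are orthogonal idempotents, so they give a decomposition $Rf_*\bb Q=\bigoplus_kK_k$.

Over $B^\sm$, the transpose of $\Gamma_N$ acts as pullback along a map of torsors under the Jacobian with
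linear part $N$. It therefore acts on $R^jf_*\bb Q$ as multiplication by $N^j$. Hence $p_k^t$ acts on this
local system as the identity if $j=k$, and as zero otherwise. Thus
\[
K_k|_{B^\sm}\cong(R^kf_*\bb Q)|_{B^\sm}[-k].
\]
By the decomposition theorem and the full support hypothesis, $Rf_*\bb Q$ is a direct sum of shifted simple
intersection complexes with support $B$. By the Krull--Schmidt property, so is its summand $K_k$. Such a
complex is determined by its restriction to $B^\sm$. This proves (4), and completes the proof of
Theorem~\ref{thm:C}.\qed

\end{document}
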